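\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand\C{\mathbb{C}}
\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\newcommand\CP{\mathbb{CP}}
\newcommand\J{\mathcal{J}}
\newcommand\eps{\varepsilon}

\begin{document}

\title{Chern numbers of generalized complex manifolds: an obstruction to integrability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A generalized almost complex structure on a closed $2n$-manifold determines two almost complex structures $I_+$ and $I_-$. We prove that integrability, with respect to any twisting three form, forces a linear relation among the mixed Chern numbers of $I_+$ and $I_-$. As a result, the $h$-principle for generalized complex structures fails in every even dimension $\geq 6$, and for both parities. We then construct enough examples to show that integrability forces no other linear relation.
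\end{abstract}

\maketitle

\section{Introduction}

The generalized complex structures of Hitchin \cite{Hi03} and Gualtieri \cite{Gu11} include complex and symplectic structures as extreme cases, and they may pass from one to the other within a connected manifold. A basic problem is to determine what their integrability says about topology. Baird and Lin \cite{BL09} found constraints in the presence of a Hamiltonian torus action. In this paper we find a constraint which holds on every closed generalized complex manifold.

Up to homotopy, a generalized almost complex structure $\J$ on a manifold $M$ of dimension $2n$ is the same thing as a pair of almost complex structures $I_+,I_-$ (see \S\ref{review}). Let $M_\pm$ denote $M$ with the orientation of $I_\pm$. For closed $M$, set $c=c_1(I_+)+c_1(I_-)$ and
\[
\kappa(M,\J)=\int_{M_+}c\,c_{n-1}(I_+)-\int_{M_-}c\,c_{n-1}(I_-).
\]
This integer depends only on the homotopy class of $\J$. Our main result is

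\begin{theorem}\label{th1}
Let $(M,\J)$ be a closed $H$-twisted generalized complex manifold of dimension $2n$. Then $\kappa(M,\J)=0$. More generally, let $L$ be the Lie algebroid of $\J$. Then every class $\beta$ in the kernel of $H^2(M;\C)\to H^2(L)$ satisfies
\begin{equation}\label{main}
\int_{M_+}\beta\,c_{n-1}(I_+)=\int_{M_-}\beta\,c_{n-1}(I_-).
\end{equation}
\end{theorem}

Nothing is assumed about $H$, about the type of $\J$, or about the singularities of the type change locus. The identity is false without integrability, and we obtain

\begin{theorem}\label{th2}
For every $n\geq 3$ and each parity, the manifold $\CP^3\times (S^2)^{n-3}$ has infinitely many homotopy classes of generalized almost complex structures of that parity which contain no generalized complex structure, twisted or untwisted.
\end{theorem}

For instance, on $\CP^3$ any two even classes occur as $c_1(I_+)$ and $c_1(I_-)$ for some generalized almost complex structure, but an integrable one must have $c_1(I_+)=\pm c_1(I_-)$. Applying Theorem \ref{th1} to both structures of a generalized K\"ahler pair gives

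\begin{corollary}\label{gk}
The two complex structures of a closed generalized K\"ahler manifold of dimension $2n$ have the same Chern number $c_1c_{n-1}$.
\end{corollary}

Our last result says that $\kappa$ is the only obstruction of its kind. By a \emph{characteristic number} we mean the integral over $M_+$ of a rational polynomial in the Chern classes of $I_+$ and $I_-$.

\begin{theorem}\label{th3}
Fix a dimension $2n\geq 6$ and a parity. A characteristic number vanishes on all closed generalized complex manifolds of this dimension and parity if and only if it is a rational multiple of $\kappa$, as a function on closed generalized almost complex manifolds of this dimension and parity.
\end{theorem}

When $\J$ has constant type $k$, the vanishing of $\kappa$ is classical. In that case there is a transversely holomorphic foliation, with tangent bundle $T_{\mathcal F}$ and normal bundle $N_{\mathcal F}$, and
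\[
\kappa=4\int_{M_+} c_1(N_{\mathcal F})\,c_k(N_{\mathcal F})\,c_{n-k-1}(T_{\mathcal F}),
\]
which is zero by Bott's vanishing theorem \cite{Bo70}. Where the type jumps, Bott's argument breaks down, and classes which it would otherwise kill can be nonzero. Polishchuk \cite{Po97} and Gualtieri--Pym \cite{GP13} exploited this to study the degeneracy loci of holomorphic Poisson structures. Theorem \ref{th1} says that one of Bott's relations survives arbitrary type change.

The Chern classes of $I_\pm$ were introduced in \cite{Gu11}, and Cavalcanti \cite{Ca13} used them to distinguish components of the space of generalized complex structures. In dimension four, Cavalcanti and Wensink \cite{CW26} have recently found almost complex manifolds with no \emph{stable} generalized complex structure. We know of no earlier example in dimension $\geq 6$ of a generalized almost complex structure which is not homotopic to an integrable one. Note that $\kappa=0$ when $I_-=\pm I_+$. Our results therefore exclude homotopy classes, and they do not produce an almost complex manifold without any generalized complex structure.

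The proof of Theorem \ref{th1} is modelled on analytic torsion. The complex of $L$ is elliptic, and one may consider the constant term in the heat supertrace of its number operator, as in \cite{RS73}, \cite{BGS88}. We compute the part of this term which is linear in $\beta$ in two ways, by deforming the complex towards the Dirac operator of $I_+$ or towards that of $I_-$. We work throughout with symbols, in the spirit of Getzler \cite{Ge83}, so that the argument involves only finite dimensional Gaussian integrals. The graded Poisson bracket we use is due to Rothstein \cite{Ro91}, and the description of a Lie algebroid by a cubic Hamiltonian is standard, see \cite{Roy02}.

We set up these integrals in \S\ref{bracket} and prove Theorem \ref{th1} in \S\ref{constraint}. Theorem \ref{th2} and Corollary \ref{gk} follow in \S\ref{classes}. In \S\ref{examples} we construct type changing structures on projective bundles over a nilmanifold, and use them to prove Theorem \ref{th3}.

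\section{Review of generalized complex structures and their Chern classes}\label{review}

We refer to \cite{Gu11} and \cite{Gu14} for the material in this section. Write $T=TM$. A \textbf{generalized almost complex structure} is an orthogonal endomorphism $\J$ of $T\oplus T^*$ with $\J^2=-1$. Let $L$ be its $i$-eigenbundle and $\pi:L\to T_\C$ the projection. The \textbf{type} of $\J$ at a point is the codimension of $\pi(L)$. Its residue mod $2$ is locally constant and is called the \textbf{parity}.

Given a closed real three form $H$, we call $\J$ an $H$-\textbf{twisted generalized complex structure} if $\Gamma(L)$ is closed under the $H$-twisted Courant bracket. In this case $L$ is a complex Lie algebroid with anchor $\pi$. Thus $\Gamma(\wedge L^*)$ has a derivation $d_L$ of degree one with $d_L^2=0$, and $\pi^*$ is a chain map from the de Rham complex. We write $H^*(L)$ for the cohomology of $d_L$. This is the only consequence of integrability used in the proof of Theorem \ref{th1}.

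Locally, $L$ is the annihilator of a pure spinor $\varphi\in\Gamma(\wedge T^*_\C)$ under the action $(X+\xi)\cdot\varphi=\iota_X\varphi+\xi\wedge\varphi$. If $\varphi$ can be chosen closed, then $\J$ is integrable with $H=0$.

Choose a maximal positive definite $\J$-invariant subbundle $C_+\subset T\oplus T^*$, and let $C_-=C_+^\perp$. The space of such choices is contractible. The bundles $C_\pm$ are the graphs of $b\pm g$, for a two form $b$ and a Riemannian metric $g$. Projecting $-\J|_{C_\pm}$ to $T$ gives two $g$-orthogonal almost complex structures $I_\pm$. Setting $\ell_\pm=L\cap (C_\pm\otimes\C)$, we have
\begin{equation}\label{split}
L=\ell_+\oplus\ell_-,\qquad \pi:\ell_\pm\xrightarrow{\ \cong\ }T^{0,1}_\pm .
\end{equation}
The type equals $\dim (T^{0,1}_+\cap T^{0,1}_-)$. Hence $I_+$ and $I_-$ induce the same orientation exactly when the parity is that of $n$. Conversely, any triple $(g,I_+,I_-)$ determines a generalized almost complex structure, by taking $b=0$.

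\begin{example}\label{kahler}
Let $(M,g,I,\omega)$ be K\"ahler. The triple $(g,I,I)$ gives the complex structure, of type $n$, and $(g,I,-I)$ gives a symplectic structure, of type $0$. Suppose that $f$ is a holomorphic submersion from $M$ to a curve with local coordinate $z$. Take $I_+=I$, and let $I_-$ be $-I$ on $\ker df$ and $I$ on its orthogonal complement. The resulting structure has type $1$. It is integrable, since it has the closed pure spinor $f^*dz\wedge e^{-i\omega}$.
\end{example}

\begin{lemma}\label{module}
If $\J$ is integrable, then $c_1(I_+)+c_1(I_-)$ maps to zero in $H^2(L)$.
\end{lemma}

\begin{proof}
For any Lie algebroid, the line bundle $\det L\otimes\det T^*_\C$ has the flat $L$-connection $D_a(s\otimes\mu)=[a,s]\otimes\mu+s\otimes\mathcal L_{\pi a}\mu$, see \cite{ELW99}. An ordinary connection on this bundle induces an $L$-connection of the form $D+\theta$ with $\theta\in\Gamma(L^*)$. Its curvature therefore pulls back to $d_L\theta$. By \eqref{split}, the first Chern class of the bundle in $H^2(M;\C)$ is $-c_1(I_+)-c_1(I_-)$.
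\end{proof}

\section{The Rothstein bracket and Gaussian averages}\label{bracket}

In this section $M$ is a closed manifold of dimension $2n$, $L$ is a complex vector bundle of rank $2n$ with a connection $\nabla$, and $F$ is a closed complex two form.

\subsection{The bracket and the trace}

Give $V=L^*\oplus L$ the symmetric form $(\chi+\eta,\chi'+\eta')=\chi(\eta')+\chi'(\eta)$ and the induced connection. We write $\eta_a$ for a local frame of $L$ and $\chi^a$ for the dual frame, and we set
\[
N=\sum_a\chi^a\eta_a\in\Gamma(\wedge^2V).
\]
Let $\eps$ be an even variable with $\eps^2=0$. Let $\mathcal A$ be the supercommutative algebra of smooth sections, over the real cotangent bundle $T^*M$, of the pullback of $\wedge V\otimes\C[\eps]$. A complex vector field $X$ defines a fibrewise linear function $p_X\in\mathcal A$. There is a unique even, graded skew-symmetric, $\C[\eps]$-bilinear biderivation of $\mathcal A$ such that
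\begin{equation}\label{rel}
\begin{gathered}
\{v,w\}=(v,w),\qquad \{f,\phi\}=0,\qquad \{p_X,\phi\}=\nabla_X\phi,\\
\{p_X,p_Y\}=p_{[X,Y]}+R(X,Y)+\eps F(X,Y),
\end{gathered}
\end{equation}
for $v,w\in\Gamma(V)$, $f\in C^\infty(M)$ and $\phi\in\Gamma(\wedge V)$. Here the curvature $R(X,Y)$ is regarded as the element of $\wedge^2V$ which acts on $V$ by $\{R(X,Y),\cdot\}$. It lies in $L^*\otimes L$.

We call an element of $\mathcal A$ \textbf{polynomial} if it is polynomial along the fibres of $T^*M$. The polynomial elements carry three gradings. The table gives the degrees of the generators and the amount by which the bracket shifts each degree.
\[
\begin{array}{l|cccc|c}
 & \chi^a & \eta_a & p_X & \eps & \{\cdot,\cdot\}\\ \hline
\text{weight} & 1 & 1 & 2 & 2 & -2\\
\text{charge} & 1 & -1 & 0 & 0 & 0\\
\text{order} & 0 & 1 & 1 & 1 & -1
\end{array}
\]
The operator $\{N,\cdot\}$ multiplies a homogeneous element by its charge.

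Suppose that $f\in\mathcal A$ and its derivatives decrease rapidly along the fibres. Define $\tau(f)$ by taking the coefficient of $\eps\,\chi^1\eta_1\cdots\chi^{2n}\eta_{2n}$ in $f$ and integrating it over $T^*M$ against the Liouville measure. This does not depend on the frame.

\begin{lemma}\label{trace}
\begin{itemize}
\item[(a)] Let $\nabla'=\nabla+\{a,\cdot\}$ be any metric connection on $V$, where $a\in\Omega^1(\wedge^2V)$. The elements $p'_X=p_X+a(X)$ satisfy \eqref{rel} with $\nabla'$ and its curvature in place of $\nabla$ and $R$. The value of $\tau$ is unchanged if $p'$ is treated as the fibre variable.
\item[(b)] The bracket satisfies the graded Jacobi identity.
\item[(c)] If $f$ is polynomial and $f'$ is rapidly decreasing, then $\tau(\{f,f'\})=0$.
\end{itemize}
\end{lemma}

\begin{proof}
The first statement in (a) is the usual formula for the curvature of $\nabla'$. Translating the fibre variable by an even nilpotent section of $\wedge V\otimes\C[\eps]$ is given by a finite Taylor series. It changes a function by derivatives along the fibre, and so preserves $\tau$.

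On a coordinate ball with frame $\chi^a,\eta_a$, write $\nabla_{\partial_i}=\partial_i+\{a_i,\cdot\}$ and $F=d(\sum A_i\,dx^i)$. The elements $\bar p_i=p_{\partial_i}-a_i-\eps A_i$ have zero bracket with each other and with the frame, and $\{\bar p_i,x^j\}=\delta_i^j$. In the variables $x,\bar p,\chi,\eta$ the bracket is thus the standard one with constant coefficients, which proves (b). A standard bracket is a sum of derivatives with respect to these variables, and $\tau$ kills all such derivatives. This proves (c) when $f'$ is supported over a compact subset of the ball. The general case follows by applying a partition of unity to $f'$.
\end{proof}

\subsection{Elliptic elements}

An element $Q$ of weight $3$ is a section of $(V\otimes T_\C)\oplus\wedge^3V\oplus\eps V$, and is odd. We call its first component the \textbf{leading part}. The element $\Delta=\frac12\{Q,Q\}$ has weight $4$. It is the sum of a nilpotent element and a quadratic form on $T^*M$, and the quadratic form depends only on the leading part of $Q$.

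\begin{definition}
We call $Q$ \textbf{elliptic} if this quadratic form has positive definite real part. For elliptic $Q$ and polynomial $f$ we set
\[
\langle f\rangle_Q=\tau(fe^{-\Delta}).
\]
We define a one form $\alpha$ on the space of elliptic elements by $\alpha_Q(\dot Q)=\langle Q\dot Q\rangle_Q$.
\end{definition}

We only use $\alpha$ on smooth families with one or two parameters, and we omit the subscript $Q$ when it is clear. Write $D=\{Q,\cdot\}$. This is an odd derivation with $DQ=2\Delta$, and $D\Delta=0$ by the Jacobi identity. Lemma \ref{trace}(c) therefore gives
\begin{equation}\label{stokes}
\langle Df\rangle=0
\end{equation}
for every polynomial $f$. Along a path of elliptic elements we have $\dot\Delta=D\dot Q$.

\begin{lemma}\label{closed}
The one form $\alpha$ is closed.
\end{lemma}

\begin{proof}
For $t>0$, consider the automorphism of $\mathcal A$ which scales $V$ by $t$, and scales $\eps$ and the fibre variables by $t^2$. It multiplies $\tau$ by $t^{4n}\cdot t^2\cdot t^{-4n}=t^2$. If $f$ has weight $6$, it follows that $t^4\tau(fe^{-t^4\Delta})$ is independent of $t$. Differentiating at $t=1$, we get
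\begin{equation}\label{scale}
\langle\Delta f\rangle=\langle f\rangle .
\end{equation}
Now take a two parameter family, and put $u=\partial_1Q$ and $v=\partial_2Q$. Since $u$ and $v$ are odd,
\[
\partial_1\langle Qv\rangle-\partial_2\langle Qu\rangle
=2\langle uv\rangle-\langle Q(v\,Du-u\,Dv)\rangle
=2\langle uv\rangle-\langle Q\,D(uv)\rangle .
\]
Applying \eqref{stokes} to $Quv$ gives $\langle Q\,D(uv)\rangle=2\langle\Delta uv\rangle$. So the right hand side vanishes by \eqref{scale}.
\end{proof}

\begin{lemma}\label{variation}
Consider a path of elliptic elements $Q=\delta+h$, where $\delta$ has charge $1$ and $h$ has charge $-1$. Then
\[
\frac{d}{ds}\langle N\rangle+\alpha(\dot Q)=2\langle h\dot Q\rangle .
\]
\end{lemma}

\begin{proof}
We have $DN=-\{N,Q\}=h-\delta=2h-Q$. Applying \eqref{stokes} to $N\dot Q$, we find
\[
\frac{d}{ds}\langle N\rangle=-\langle N\,D\dot Q\rangle=\langle (DN)\dot Q\rangle=2\langle h\dot Q\rangle-\langle Q\dot Q\rangle .\qedhere
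\]
\end{proof}

\section{Constraint on the Chern numbers}\label{constraint}

We now prove Theorem \ref{th1}. We may assume that $M$ is connected. Represent $\beta$ by a closed two form $F$, and choose $\theta\in\Gamma(L^*)$ with $\pi^*F=d_L\theta$. Choose a connection $\nabla$ on $L$ which preserves $\ell_+$ and $\ell_-$, and form the algebra $\mathcal A$ of \S\ref{bracket}.

By \eqref{split}, $V$ is the orthogonal sum of the bundles $V_\pm=\ell_\pm^*\oplus\ell_\pm$. Let $Z_1,\dots,Z_n$ be a local frame of $T^{1,0}_+$ with $g(Z_a,\bar Z_b)=\delta_{ab}$. Let $\eta_1,\dots,\eta_n$ be the frame of $\ell_+$ with $\pi\eta_a=\bar Z_a$, and complete it by a frame $\eta_{n+1},\dots,\eta_{2n}$ of $\ell_-$. The elements
\[
\delta_+=\sum_{a=1}^n\chi^ap_{\bar Z_a},\qquad h_+=\sum_{a=1}^n\eta_a\,p_{Z_a},\qquad Q_+=\delta_++h_+
\]
are globally defined. So is the isometry $\sigma_+:T_\C\to V_+$ given by $Z_a\mapsto\chi^a$ and $\bar Z_a\mapsto\eta_a$. For a real orthonormal frame $X_1,\dots,X_{2n}$ we have $Q_+=\sum_i\sigma_+(X_i)\,p_{X_i}$. Define $\delta_-$, $h_-$, $Q_-$ and $\sigma_-$ in the same way, with the roles of $+$ and $-$ exchanged.

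We will join $Q_+$ to $Q_-$ by two paths of elliptic elements. The first uses the Lie algebroid structure, and the second uses the metric.

\subsection{The path through the Lie algebroid differential}

\begin{lemma}\label{theta}
There is an element $\Theta$ of weight $3$, charge $1$ and order $1$, with leading part $\delta_++\delta_-$, such that $\{\Theta,\Theta\}=0$.
\end{lemma}

\begin{proof}
Note that $\delta_++\delta_-=\sum_{a=1}^{2n}\chi^ap_{\pi\eta_a}$. The derivations $d_L$ and $\{\delta_++\delta_-,\cdot\}$ of $\Gamma(\wedge L^*)$ agree on functions. Their difference is therefore the bracket with a section of $\wedge^2L^*\otimes L$. Adding this section to $\delta_++\delta_-$, we obtain an element $\Theta_0$ with $\{\Theta_0,\cdot\}=d_L$ on $\Gamma(\wedge L^*)$.

The element $\frac12\{\Theta_0,\Theta_0\}$ is a section of $(\wedge^2L^*\otimes T_\C)\oplus(\wedge^3L^*\otimes L)\oplus\eps\wedge^2L^*$. It acts on $\Gamma(\wedge L^*)$ as $d_L^2=0$. Evaluating on functions, and then on sections of $L^*$, shows that its first two components vanish. By \eqref{rel}, the third is $\eps\,\pi^*F$. Hence $\Theta=\Theta_0-\eps\theta$ satisfies $\frac12\{\Theta,\Theta\}=\eps(\pi^*F-d_L\theta)=0$.
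\end{proof}

Let $\gamma_1$ be the path made of the three line segments
\[
Q_+=\delta_++h_+\ \longrightarrow\ \Theta+h_+\ \longrightarrow\ \Theta+h_-\ \longrightarrow\ \delta_-+h_-=Q_- .
\]
At each of its points the quadratic part of $\Delta$ is $\frac12|p|^2$, so the path consists of elliptic elements. Each point has the form $\delta+h$ required in Lemma \ref{variation}.

\begin{lemma}\label{vanish}
Along $\gamma_1$ we have $\langle h\dot Q\rangle=0$.
\end{lemma}

\begin{proof}
On the middle segment $\delta=\Theta$. Lemma \ref{theta} gives $\Delta=\{\Theta,h\}+\frac12\{h,h\}$, whose terms have charge $0$ and $-2$. The product $h\dot Q$ has charge $-2$. Thus every term of $h\dot Qe^{-\Delta}$ has negative charge, and $\tau$ kills it.

The other two segments are exchanged by symmetry, so consider the first. Here $h=h_+$, and both $\delta$ and $\dot Q=\Theta-\delta_+$ have order $1$. Use $p_{Z_a},p_{\bar Z_a}$ as fibre variables, and call the generators
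\[
\eps,\qquad p_{\bar Z_1},\dots,p_{\bar Z_n},\qquad \eta_{n+1},\dots,\eta_{2n}
\]
\emph{marked}. They all have order $1$, so a monomial of order $1$ has at most one marked factor. The element $h_+$ has no marked factors.

We claim that every monomial of $\Delta=\frac12\{\delta,\delta\}+\{\delta,h_+\}+\frac12\{h_+,h_+\}$ has at most one marked factor. The bracket of two elements of order $1$ has order $1$, which deals with $\{\delta,\delta\}$. Expand the other two terms by the Leibniz rule. Each resulting term is a bracket of two elements of order $1$, multiplied by factors $\eta_a$ or $p_{Z_a}$ with $a\leq n$. These factors are unmarked, which proves the claim.

Write $\Delta=\sum_a|p_{Z_a}|^2+\Delta'$ with $\Delta'$ nilpotent. Then
\[
\langle h_+\dot Q\rangle=\sum_m\frac{(-1)^m}{m!}\,\tau\Big(h_+\dot Q\,(\Delta')^m\,e^{-\sum|p_{Z_a}|^2}\Big).
\]
A monomial of $h_+\dot Q(\Delta')^m$ has weight $6+4m$ and at most $m+1$ marked factors. Suppose that it contributes to the integral over some fibre. Then it contains $\eps$ and all $4n$ odd generators. Since the Gaussian is invariant under $p_{Z_a}\mapsto e^{it}p_{Z_a}$, it also contains the same number $k$ of factors $p_{Z}$ and of factors $p_{\bar Z}$. Comparing weights gives $6+4m=2+4n+4k$, so that $m=n+k-1$. But then the number of marked factors is $1+k+n=m+2$, a contradiction.
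\end{proof}

\subsection{The path through Dirac symbols}

Let $V=W\oplus W'$ be an orthogonal decomposition, $\sigma:T_\C\to W$ an isometry, and $\nabla'$ a metric connection on $V$ which preserves $W$ and $W'$. Put $\psi^i=\sigma(X_i)$. With $p'$ as in Lemma \ref{trace}(a), define
\[
Q(\sigma,\nabla')=\sum_i\psi^i\,p'_{X_i}.
\]
Since $\nabla'\psi^i$ takes values in $W$, the relations \eqref{rel} give
\begin{equation}\label{lich}
\Delta=\tfrac12|p'|^2+\sum_{i<j}\psi^i\psi^j\big(R^W_{ij}+R^{W'}_{ij}+\eps F_{ij}+p'_{T_{ij}}\big).
\end{equation}
Here $R^W_{ij}\in\wedge^2W$ and $R^{W'}_{ij}\in\wedge^2W'$ are the two parts of the curvature of $\nabla'$, and the $T_{ij}$ are certain complex vector fields. In this notation $Q_\pm=Q(\sigma_\pm,\nabla)$.

\begin{lemma}\label{ends}
There is a constant $C_n\neq0$, depending only on $n$, such that
\[
\langle N\rangle_{Q_+}=C_n\int_{M_+}\beta\,c_{n-1}(I_-),\qquad
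\langle N\rangle_{Q_-}=C_n\int_{M_-}\beta\,c_{n-1}(I_+).
\]
\end{lemma}

\begin{proof}
The definitions of $N$ and $\tau$ are symmetric in $+$ and $-$, so it suffices to treat $Q_+$. Use \eqref{lich} with $W=V_+$ and $W'=V_-$, and write $N=N_++N_-$ with $N_\pm\in\wedge^2V_\pm$. A monomial of $Ne^{-\Delta}$ which contributes to $\tau$ contains $\eps$ and all $2n$ generators of $V_-$. It therefore uses one term $\eps\psi^i\psi^jF_{ij}$ and at least $n-1$ terms $\psi^i\psi^jR^{W'}_{ij}$. These already exhaust the $2n$ generators $\psi^i$, so the only other factor is $N_-$.

Let $R^b_a$ be the curvature matrix of $\ell_-$, so that $R^{W'}=-\sum_{a,b>n}R^b_a\chi^a\eta_b$. For an $n\times n$ matrix $B$ with commuting entries, the top coefficient of $\exp(\sum B^b_a\chi^a\eta_b)$ is $\det B$. The top coefficient of $N_-\exp(-R^{W'})$ is thus the form
\[
P=\frac{d}{dt}\Big|_{t=0}\det(t+R).
\]
Next, $\sigma_+$ identifies $Z_1\wedge\bar Z_1\wedge\dots\wedge Z_n\wedge\bar Z_n$ with $\chi^1\eta_1\cdots\chi^n\eta_n$, and the former is $i^n$ times the unit volume element of $M_+$. The Gaussian has integral $(2\pi)^n$ over each fibre. Therefore
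\[
\langle N\rangle_{Q_+}=-(2\pi)^n\,i^{-n}\int_{M_+}F\wedge P .
\]
By Chern--Weil theory, $P$ represents a universal nonzero multiple of $c_{n-1}(\ell_-)=(-1)^{n-1}c_{n-1}(I_-)$.
\end{proof}

Let $\nabla^0$ be the connection on $V_+\oplus V_-$ obtained from the Levi-Civita connection of $g$ by means of $\sigma_+$ and $\sigma_-$. Put $\sigma_t=\cos t\,\sigma_++\sin t\,\sigma_-$. Let $\gamma_2$ be the path which goes linearly from $Q_+$ to $Q(\sigma_+,\nabla^0)$, then follows $Q(\sigma_t,\nabla^0)$ for $0\leq t\leq\pi/2$, and then goes linearly from $Q(\sigma_-,\nabla^0)$ to $Q_-$.

\begin{lemma}\label{dirac}
The form $\alpha$ vanishes along $\gamma_2$.
\end{lemma}

\begin{proof}
At each point of the path we use the corresponding fibre variable $p'$, as Lemma \ref{trace}(a) allows.

A point of the first segment is $Q(\sigma_+,\nabla')$ for a metric connection $\nabla'$ preserving $V_\pm$. The velocity is $\dot Q=\sum\psi^ia_i$ with $a_i\in\wedge^2V_+\oplus\wedge^2V_-$. Each monomial of $Q\dot Q$ thus has at least two factors $\psi^i$, at most two generators of $V_-$, and no $\eps$. To contribute to $\tau$, it must be multiplied by at least $n$ terms from the sum in \eqref{lich}: one to supply $\eps$, and $n-1$ to supply the other generators of $V_-$. The product contains at least $2n+2$ factors $\psi^i$, so it is zero. The same argument applies to the last segment.

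On the middle part, take $W=\sigma_t(T_\C)$ and $W'=\dot\sigma_t(T_\C)$. These bundles are orthogonal and are preserved by $\nabla^0$. Both $Q$ and $\Delta$ have even degree in $W'$, while $\dot Q=\sum\dot\sigma_t(X_i)\,p'_{X_i}$ has degree one. Since $W'$ has even rank, $\tau(Q\dot Qe^{-\Delta})=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Consider the elements of weight $3$ with leading part
\[
a_+\delta_++a_-\delta_-+b_+h_++b_-h_-,
\]
where $a_\pm,b_\pm\geq 0$ are constants and $a_+b_++a_-b_->0$. They are elliptic, because the quadratic part of $\Delta$ is $\frac12(a_+b_++a_-b_-)|p|^2$. They form a set which is star-shaped about $Q_++Q_-$ and contains both $\gamma_1$ and $\gamma_2$. Lemmas \ref{closed} and \ref{dirac} now give $\int_{\gamma_1}\alpha=\int_{\gamma_2}\alpha=0$. By Lemmas \ref{variation} and \ref{vanish},
\[
\langle N\rangle_{Q_-}-\langle N\rangle_{Q_+}=-\int_{\gamma_1}\alpha=0 .
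\]
By Lemma \ref{ends}, this says that $\int_{M_+}\beta\,c_{n-1}(I_-)=\int_{M_-}\beta\,c_{n-1}(I_+)$. Multiplying both sides by the sign which relates the two orientations gives \eqref{main}. Finally, Lemma \ref{module} allows us to take $\beta=c_1(I_+)+c_1(I_-)$, and so $\kappa=0$.
\end{proof}

\section{Homotopy classes without integrable representatives}\label{classes}

\begin{proof}[Proof of Theorem \ref{th2}]
On a closed oriented six-manifold, every integral lift of $w_2$ is the first Chern class of an almost complex structure inducing the given orientation \cite[Theorem 9]{Wa66}. Let $x$ be the standard generator of $H^2(\CP^3;\Z)$. Since $\CP^3$ is spin, for any integers $a,b$ we can choose $I_\pm$ with $c_1(I_+)=2ax$ and $c_1(I_-)=2bx$. We take $I_+$ to induce the standard orientation, and $I_-$ to induce either one. After a homotopy, both are orthogonal for the same metric. They then define a generalized almost complex structure, which is odd if the orientations agree and even if they do not.

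From $p_1=4x^2=c_1^2-2c_2$ we get $c_2(I_+)=(2a^2-2)x^2$ and $c_2(I_-)=(2b^2-2)x^2$. Therefore
\[
\kappa=\begin{cases}4(a+b)(a^2-b^2)&\text{in the odd case,}\\ 4(a+b)(a^2+b^2-2)&\text{in the even case.}\end{cases}
\]
In each case $\kappa$ takes infinitely many values, and $\kappa=0$ forces $a=\pm b$.

The Whitney formula gives $\kappa(M\times M')=\kappa(M)e(M')+e(M)\kappa(M')$, where $e$ is the Euler characteristic. Taking the product with a symplectic $S^2$ thus doubles $\kappa$ and preserves the parity. So $\kappa$ takes infinitely many nonzero values on $\CP^3\times(S^2)^{n-3}$ in each parity, and Theorem \ref{th1} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{gk}]
The two generalized complex structures of a generalized K\"ahler manifold correspond to the pairs $(I_+,I_-)$ and $(I_+,-I_-)$, where $I_\pm$ are its two complex structures \cite{Gu14}. Replacing $I_-$ by $-I_-$ multiplies $c_j(I_-)$ by $(-1)^j$ and the orientation by $(-1)^n$. Theorem \ref{th1} for the two pairs therefore reads
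\[
\int_{M_+}\big(c_1(I_+)\pm c_1(I_-)\big)c_{n-1}(I_+)=\pm\int_{M_-}\big(c_1(I_+)\pm c_1(I_-)\big)c_{n-1}(I_-).
\]
Adding the two equations gives the result.
\end{proof}

\section{New examples and uniqueness of the constraint}\label{examples}

We write $s_j$ for the $j$-th power sum of the Chern roots of a complex vector bundle.

\subsection{Two families of projective bundles}

\begin{lemma}\label{proj}
Let $E$ be a line bundle over a closed oriented four-manifold $S$, with $\int_Sc_1(E)^2\neq0$. For $r\geq2$, let $T_v$ be the vertical tangent bundle of $\mathbb P(E\oplus\C^{r-1})$. Then $\int s_{r+1}(T_v)\neq0$. If $r=2$, then $s_3(T_v)=s_1(T_v)^3$. If $r=3$, then $\int(s_1^4-4s_1s_3)(T_v)\neq0$.
\end{lemma}

\begin{proof}
Put $w=c_1(T_v)/r$. The Chern roots of $T_v\oplus\C$ are $w+l_i$, where $l_1=(1-\frac1r)c_1(E)$ and $l_i=-\frac1rc_1(E)$ for $i>1$. We have $\sum l_i=0$. The class $q=\sum l_i^2=(1-\frac1r)c_1(E)^2$ satisfies $\int qw^{r-1}\neq0$. The relation $\prod(w+l_i)=0$ becomes $w^r=\frac12qw^{r-2}$, so
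\[
s_{r+1}(T_v)=rw^{r+1}+\binom{r+1}{2}qw^{r-1}=\frac{r(r+2)}2\,qw^{r-1}.
\]
For $r=2$, $T_v$ is a line bundle. For $r=3$ we get $s_1^4=\frac{81}2qw^2$ and $s_1s_3=\frac{27}2qw^2$.
\end{proof}

Our first family consists of symplectic fibrations over a complex base, like the examples of Lin described in \cite[\S1]{BL09}.

\begin{example}\label{X}
Let $X_2$ be a projective surface of nonzero signature with a holomorphic submersion to a curve \cite{Ko67}. For $j\geq3$, let $X_j$ be the bundle $\mathbb P(\mathcal O(1,1)\oplus\C^{j-2})$ over $\CP^1\times\CP^1$, with its submersion to the first factor. By Example \ref{kahler}, $X_j$ is a generalized complex manifold of dimension $2j$ and type $1$. We have $\int s_j(I_+)\neq0$, by the signature theorem for $j=2$ and by Lemma \ref{proj} for $j\geq3$. For odd $k$, the class $s_k(I_+)+s_k(I_-)$ is pulled back from the curve.
\end{example}

In the second family the fibres are complex and the type changes. The case $j=3$ is a compact version of the structures on line bundles over type one manifolds studied by Cavalcanti and Gualtieri \cite{CG15}.

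\begin{proposition}\label{Y}
There is a pair $(S,E)$ as in Lemma \ref{proj} with the following property. For each $j\geq3$, the $2j$-manifold $Y_j=\mathbb P(E\oplus\C^{j-2})$ has a generalized complex structure with the parity of $j-1$, such that $(TY_j,I_+)$ and $(TY_j,I_-)$ are both isomorphic to $T_v\oplus\C^2$.
\end{proposition}

\begin{proof}
Consider the simply connected nilpotent Lie group with left invariant coframe $e^1,\dots,e^5$ and
\[
de^1=de^2=0,\qquad de^3=e^{12},\qquad de^4=e^{13},\qquad de^5=\xi:=e^{14}+e^{23}.
\]
The structure constants are rational, so the group has a lattice by Malcev's criterion. The quotient is a principal circle bundle over a nilmanifold $S$ with coframe $e^1,\dots,e^4$. The associated line bundle $E$ has a connection with curvature $-i\mu\xi$, for some real $\mu\neq0$. Since $\xi^2=2e^{1234}$, we have $\int_Sc_1(E)^2\neq0$. Put
\[
\Omega=e^1+ie^2,\qquad C=-e^{24}+ie^{34}.
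\]
Then $d\Omega=0$ and $dC=-e^{123}+ie^{124}=-\xi\wedge\Omega$.

Let $m=j-2$. Trivialize $E$ locally, with connection form $A$, and use homogeneous fibre coordinates $z_0,\dots,z_m$, with $z_0$ along $E$. On the dense open set where no $z_i$ vanishes, the forms
\[
\zeta=d\log(z_0/z_1)+A,\qquad \gamma=d\log(z_2/z_1)\wedge\dots\wedge d\log(z_m/z_1)
\]
do not depend on the trivialization. (For $m=1$ we take $\gamma=1$.) Since $d\zeta=-i\mu\xi$, the form
\[
\varphi=\gamma\wedge\exp\big(i\mu^{-1}\zeta\wedge\Omega+C\big)
\]
is closed.

We now extend the line spanned by $\varphi$ to all of $Y_j$. In a standard affine chart with fibre coordinates $w_1,\dots,w_m$, let $\Upsilon$ be the wedge product of the covariant differentials of the $w_i$. Then $\Upsilon=\pm w_1\cdots w_m\,\zeta\wedge\gamma$. The vertical vector field $Z=z_0\,\partial/\partial z_0$ satisfies $\iota_Z\zeta=1$ and $\iota_Z\gamma=0$. Hence $\pm w_1\cdots w_m\varphi$ is the member $t=1$ of the smooth family
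\[
\varphi_t=\big(t\,\iota_Z\Upsilon+(-1)^{m-1}i\mu^{-1}\,\Upsilon\wedge\Omega\big)\wedge e^{C},\qquad 0\leq t\leq1 .
\]
A change of chart multiplies $\Upsilon$ by a nowhere vanishing function, so each $\varphi_t$ spans a globally defined line bundle.

Use the connection to write $TY_j=U\oplus U'$, where $U$ is spanned by $T_v,e_1,e_2$ and $U'$ by $e_3,e_4$. The form $\Upsilon\wedge\Omega$ defines a complex structure on $U$. The first factor of $\varphi_t$ is the transform of this structure by a $(2,0)$-bivector proportional to $tZ\wedge(e_1-ie_2)$, so it defines a generalized complex structure on each fibre of $U$. The factor $e^C$ is the product of the symplectic spinor $\exp(ie^{34})$ on $U'$ and a real $B$-transform. Thus $\varphi_t$ defines a path of generalized almost complex structures.

At $t=1$ the structure is integrable on a dense open set, and hence everywhere. At $t=0$ it is a $B$-transform of the sum of a complex structure on $U\cong T_v\oplus\C$ and a symplectic structure on the trivial plane bundle $U'$. This gives the parity and the bundles $(TY_j,I_\pm)$.
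\end{proof}

\subsection{The span of the characteristic numbers}

For even $j$ the classes $s_j(I_+)$ and $s_j(I_-)$ agree, being the same polynomial in the Pontryagin classes. We call this class $s_j$. For odd $j$ we put
\[
u_j=\tfrac12\big(s_j(I_+)+s_j(I_-)\big),\qquad v_j=\tfrac12\big(s_j(I_+)-s_j(I_-)\big).
\]
Every characteristic number is the integral of a polynomial in these classes. Let $\Lambda$ be the polynomial ring over $\Q$ on variables $x_j,y_j$ ($j$ odd) and $z_j$ ($j$ even), each of degree $j\geq 1$. We record the characteristic numbers of a closed generalized almost complex $2n$-manifold in the element
\[
[M]=\int_{M_+}\exp\Big(\sum u_jx_j+\sum v_jy_j+\sum s_jz_j\Big)\in\Lambda,
\]
which is homogeneous of degree $n$. Power sums are additive, so $[M\times M']=[M][M']$. Polynomials of degree $n$ in the symbols $u_j,v_j,s_j$ correspond bijectively to linear functionals on the degree $n$ part of $\Lambda$.

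\begin{proof}[Proof of Theorem \ref{th3}]
One direction is Theorem \ref{th1}. For the other, given $\nu\in\Z/2$, let $A_\nu\subset\Lambda$ be the span of the classes of closed generalized complex manifolds of parity $\nu$. We first show that $A_\nu$ has codimension at most two in each degree $n\geq3$.

Write $\Lambda=\Lambda_0\oplus\Lambda_1$ according to the parity of the number of factors $x_j$ in a monomial. The Chern numbers of the products of projective spaces of complex dimension $k$ form a nonsingular matrix \cite[Theorem 16.7]{MS74}. As complex manifolds these products have type $k$, and they span the polynomials of degree $k$ in the $x_j$ and $z_j$, all of which lie in $\Lambda_{k\bmod 2}$. As symplectic manifolds they have type $0$, and they span the polynomials of degree $k$ in the $y_j$ and $z_j$. Taking products, we find that $\Lambda_\nu\subset A_\nu$.

Set $B_\nu=A_{\nu+1}\cap\Lambda_\nu$. Then $\Lambda/A_{\nu+1}\cong\Lambda_\nu/B_\nu$, and $B=B_0\oplus B_1$ is a graded ideal of $\Lambda$. If $M$ is generalized complex of parity $\nu+1$, then the $\Lambda_\nu$-component of $[M]$ lies in $B_\nu$. Denote this component by $\widehat M$.

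By Example \ref{X}, we have $u_1^2=0$ and $u_k=0$ for $k\geq3$ on $X_j$. So $\widehat X_j\in B_0$ involves none of the variables $x_k$. Its linear term is a nonzero multiple of $z_j$ for even $j$, and of $y_j$ for odd $j$. On $Y_j$ we have $u_k=s_k(T_v)$ for all odd $k$. For odd $j$, Lemma \ref{proj} shows that the linear term of $\widehat Y_j\in B_1$ is a nonzero multiple of $x_j$. Let $B'\subset B$ be the ideal generated by the $\widehat X_j$ for $j\geq2$ and the $\widehat Y_j$ for odd $j\geq3$. Then
\[
\Lambda/B'\cong\Q[x_1,y_1].
\]

We claim that $\widehat Y_4\in B_0$ does not lie in $B'$. Let $\lambda$ be the functional corresponding to $u_1^4-4u_1u_3$. It is $24$ times the coefficient of $x_1^4$ minus $4$ times the coefficient of $x_1x_3$. It kills all multiples of the $\widehat X_j$, and it kills $y_1\widehat Y_3$. By Lemma \ref{proj},
\[
\lambda(x_1\widehat Y_3)=4\int_{Y_3}(u_1^3-u_3)=0,\qquad \lambda(\widehat Y_4)=\int_{Y_4}(u_1^4-4u_1u_3)\neq0 .
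\]
So $\lambda$ vanishes on the degree $4$ part of $B'$ but not on $\widehat Y_4$, which proves the claim.

It follows that $\Lambda/B$ is a quotient of $\Q[x_1,y_1]/(f)$, where $f$ is a nonzero quartic form which is even in $x_1$. In each degree $n\geq3$, the parts of this ring which are even and odd in $x_1$ both have dimension two. This proves the bound on the codimension.

Now fix $n\geq3$ and $\nu$, and let $o=(-1)^{n-\nu}$ be the relative orientation of $I_+$ and $I_-$. Consider the functionals defined by
\[
c_n(I_+)-o\,c_n(I_-)\qquad\text{and}\qquad c\,\big(c_{n-1}(I_+)-o\,c_{n-1}(I_-)\big).
\]
The first is nonzero on $\Lambda$, since its terms in $u_1$ and $v_1$ alone are $\frac1{n!}\big((u_1+v_1)^n-o(u_1-v_1)^n\big)$. It vanishes on every generalized almost complex manifold of parity $\nu$, because $c_n$ is the Euler class. The second is $\kappa$. It vanishes on $A_\nu$ by Theorem \ref{th1}, but not on all generalized almost complex manifolds of parity $\nu$, by the proof of Theorem \ref{th2}. The two functionals are therefore independent, and they span the annihilator of $A_\nu$ in degree $n$. On generalized almost complex manifolds of parity $\nu$, any linear combination of them is a multiple of $\kappa$.
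\end{proof}

\end{document}
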